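\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Bohr}{\operatorname{Bohr}}

\begin{document}

\title{Efficient relative sifting, and stronger bounds for corners and Exactly-$N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jaber, Liu, Lovett, Ostuni and Sawhney proved that a corner-free subset of $G\times G$, for a finite abelian group $G$, has density at most $\exp(-c(\log|G|)^{1/600})$. We raise the exponent from $1/600$ to $1/27$, and to $1/21$ for groups of bounded exponent. It follows that the 3-player Exactly-$N$ problem has non-deterministic Number-on-Forehead complexity $\Omega((\log N)^{1/27})$.

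The proof is short. Following Kelley and Lyu, we replace the density increment iteration by a single optimization problem. We then show that a near-optimal solution can be made pseudorandom in one round, and we prove a sifting lemma for subgraphs of a sparse pseudorandom graph whose cost does not depend on how sparse that graph is.
\end{abstract}

\section{Introduction}

Kelley and Meka \cite{KM} proved that subsets of $[N]$ without $3$-term progressions have density at most $\exp(-c(\log N)^{1/12})$. The exponent was raised to $1/9$ by Bloom and Sisask \cite{BS2}, and to $1/6-o(1)$ by Raghavan \cite{Rag}. Kelley, Lovett and Meka \cite{KLM} recast the method as a theory of spread bipartite graphs, and used it to separate randomized from non-deterministic Number-on-Forehead (NOF) communication. Kelley and Lyu \cite{KL} made that theory more efficient by measuring the \emph{rate} at which density is traded against size. They asked how close these techniques can come to the right quasipolynomial bounds, and whether their gain carries over to arithmetic problems.

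The hard function in \cite{KLM,KL} is pseudorandom by design. The original problem of the NOF model, Exactly-$N$, is not. It is equivalent to a problem about corners, and there the known bounds are much weaker than for progressions. This paper closes most of that gap.

\paragraph{Corners.}
A \emph{corner} in $G\times G$ is a triple $(x,y),(x+e,y),(x,y+e)$ with $e\neq0$. Ajtai and Szemer\'edi \cite{AS} proved that corner-free subsets of $[N]^2$ have density $o(1)$, and Shkredov \cite{Shk} obtained the bound $(\log\log N)^{-c}$. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} then gave a quasipolynomial bound, with exponent $1/600$. To our knowledge this is the best bound so far. Our main result is the following.

\begin{theorem}\label{thm:corners}
There is an absolute constant $c>0$ such that, for every finite abelian group $G$, every corner-free set $A\subseteq G\times G$ satisfies
\[
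|A|\le 2\exp\big(-c(\log|G|)^{1/27}\big)\,|G|^2 .
\]
If $G$ has exponent $m\geq 2$, then $(\log|G|)^{1/27}$ may be replaced by $(\log|G|/\log m)^{1/21}$.
\end{theorem}

Embedding $[N]$ in $\mathbb{Z}/2N\mathbb{Z}$ creates no new corners. So corner-free subsets of $[N]^2$ have density $O(\exp(-c(\log N)^{1/27}))$.

\paragraph{Exactly-$N$.}
Three players have numbers $x,y,z\in[N]$ on their foreheads and must decide whether $x+y+z=N$. Chandra, Furst and Lipton \cite{CFL} introduced this problem together with the model, and solved it with $O(\sqrt{\log N})$ bits using Behrend's construction \cite{Beh}. With public randomness, $O(1)$ bits suffice.

\begin{theorem}\label{thm:nof}
The non-deterministic (and so the deterministic) 3-player NOF complexity of Exactly-$N$ is $\Omega((\log N)^{1/27})$. The complexity of deciding whether $x+y+z=0$ in $\F_2^n$ is $\Omega(n^{1/21})$.
\end{theorem}

\paragraph{Relation to earlier arguments.}
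Studying $A$ inside a container cut out by sets $X,Y,Z\subseteq G$ goes back to Shkredov. From \cite{JLLOS} we take the plan of sifting \emph{relative} to a pseudorandom container, and of keeping $Z$ much denser than $X$ and $Y$. Spreadness at a rate, and the use of a maximizer in place of an iteration, come from \cite{KL}. Lemma~\ref{lem:positivity} is the positivity and decoupling argument of \cite{KM,KLM}. Lemma~\ref{lem:flat} is a variant of the Kelley--Meka increment, with the bootstrapping of \cite{BS2}.

Two ingredients are new. The first is the relative sifting lemma (Lemma~\ref{lem:sifting}), whose proof is related to the densification of Conlon, Fox and Zhao \cite{CFZ}. The second is the potential of Section~\ref{sec:potential}, together with the one-round flattening that it permits (Proposition~\ref{prop:flatten}). The only outside results we use are standard facts about Bohr sets and the local form of Chang's lemma.

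\paragraph{What remains open.}
We do not reach the exponent $1/2$ of Behrend's construction. Our exponent is $3\cdot 9$. The factor $9$ is the one that Bloom and Sisask obtain for progressions. The factor $3$ appears because a set of density $2^{-d}$ leads to containers of density $2^{-O(d^3)}$. Can the containers be kept at density $2^{-O(d^2)}$, as in \cite{KL}?

\section{Preliminaries}

Logarithms are in base $2$. We identify sets with their indicator functions. Expectations and $L^r$ norms refer to the uniform probability measure on the relevant set, and $r^\star=r/(r-1)$. We write $\mu_S$ for the uniform distribution on $S$, and $(f*g)(x)=\sum_y f(y)g(x-y)$.

\subsection{Parameters}

Fix a small absolute constant $\eps>0$ with $1/\eps$ an integer. Constants in $O(\cdot)$ do not depend on $\eps$, while those in $O_\eps(\cdot)$ may. The integer $d$ is large in terms of $\eps$, and $o(1)$ refers to $d\to\infty$. Put
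\[
p=d/\eps,\qquad h=4dp,\qquad k=h/\eps^2,\qquad L=4dk,\qquad q=L/\eps,\qquad \eta=2^{-10L}.
\]
Thus $p$ has order $d$, while $h,k$ have order $d^2$ and $L,q$ have order $d^3$. Let $R=C_\eps L^6$, where $C_\eps$ is the constant required by Lemma~\ref{lem:flat}. A quantity is \emph{negligible} if it is at most $2^{-8L}$.

\subsection{Bohr Sets}

For a nonempty set $\Gamma$ of characters, let $B=\Bohr(\Gamma,\rho)=\{x:|\chi(x)-1|\le\rho\text{ for all }\chi\in\Gamma\}$. Its rank is $r=|\Gamma|$, and $B_\tau=\Bohr(\Gamma,\tau\rho)$. It is \emph{regular} if $\big||B_{1+\tau}|-|B|\big|\le100r|\tau||B|$ whenever $|\tau|\le1/(100r)$. Every Bohr set has a regular dilate $B_\tau$ with $\tau\in[1/2,1]$, and $|B|\ge(\rho/2\pi)^r|G|$ for $\rho\le1$ (see \cite{TV,SS}).

\begin{lemma}[Chang--Sanders; see {\cite[Proposition 5.3]{SS}}]\label{lem:chang}
Let $B=\Bohr(\Gamma,\rho)$ be regular of rank $r$, let $P\subseteq B$ have density $\beta$, and let $0<\nu\le1$. There are a set $\Lambda$ of $O(\log(2/\beta))$ characters and a radius $\rho'=\Omega\big(\rho\nu/(r^2\log(2/\beta))\big)$ with the following property. If $|\E_{t\in P}\chi(t)|\ge1/2$, then $|1-\chi(b)|\le\nu$ for all $b\in\Bohr(\Gamma\cup\Lambda,\rho')$.
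\end{lemma}

We arrange Bohr sets in a tree. The root is $G=\Bohr(\{1\},1)$. A \emph{child} of $\Bohr(\Gamma,\rho)$ is a regular Bohr set $\Bohr(\Gamma',\rho')$ with
\[
\Gamma'\supseteq\Gamma,\qquad |\Gamma'|\le|\Gamma|+R,\qquad \eta^4\rho\le\rho'\le\eta\rho .
\]
Every node has a child, and all proper descendants of $B$ lie in $B_\eta$. The Bohr sets that we actually use have depth $O_\eps(L)$. They therefore have rank $O_\eps(L^7)$, and
\begin{equation}\label{eq:size}
|B|\ge 2^{-O_\eps(L^9)}|G| .
\end{equation}
If $G$ has exponent $m$, then also $|B|\ge m^{-O_\eps(L^7)}|G|$, since $B$ contains the common kernel of $\Gamma$.

We often use the following consequence of regularity for such $B$. If $U$ is a sum of $O(L)$ subsets of $B_\eta$, then $|B+U|/|B|-1$ is negligible. Moreover, translating $\mu_B$ by an element of $U$ changes it negligibly in total variation.

\section{Spread Matrices Under a Sparse Majorant}

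\subsection{Proof Overview}

Suppose that $(x,y)$, $(x,-x-z)$ and $(-y-z,y)$ all lie in $A$. They form a corner with $e=-x-y-z$, unless $x+y+z=0$. So we are looking for triangles in a tripartite graph on $x,y,z$, and it is enough to find a pair $(x,y)\in A$ with two common neighbours $z$.

We work inside a container $\{(x,y):x\in X,\ y\in Y,\ -x-y\in Z\}$ in which $A$ has relative density at least $2^{-d}$. The graph between $X$ and $Z$ is then very sparse, since its edges must satisfy $-x-z\in Y$. Ordinary sifting would make $Z$ sparser by an amount that depends on the density of $Y$, and conversely. The bounds would then deteriorate at every step.

Lemma~\ref{lem:sifting} removes this dependence. Provided that $X$ and $Y$ are pseudorandom, doubling the density of $A$ costs a factor $2^{-O(p)}$ in $Z$ and a factor $2^{-O(k)}$ in $X$ and $Y$. There are at most $d$ doublings. So $Z$ keeps density $2^{-O(d^2)}$, which is why moments of order $d^2$ suffice, and $X,Y$ keep density $2^{-O(L)}$.

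It remains to make $X$ and $Y$ pseudorandom at the same time. Passing to a child Bohr set whenever one of them gains a constant factor should take about $L$ steps in all. The difficulty is that repairing one set can spoil the other. We show that, at a maximizer of the potential, one round of repair succeeds with constant probability. The final Bohr set has depth $O_\eps(L)$, and \eqref{eq:size} gives the exponent $27$.

\subsection{Relative Sifting}

For a matrix $a$, we write $a_x$ for its row at $x$, and $\langle a_x,a_{x'}\rangle=\E_z a(x,z)a(x',z)$.

\begin{lemma}\label{lem:sifting}
Let $\gamma=2\sqrt\eps$. Let $\cX,\cZ$ be sets of size at least $2^L$. Let $a:\cX\times\cZ\to\{0,\Delta\}$ with $\Delta\le2^{L-1}$ and $\E a\ge1-\gamma$, and let $\nu$ be a matrix with $a\le2^d\nu$. Assume the following.
\begin{enumerate}
\item[(S)] If $S\subseteq\cX$ has density $s\ge2^{-L}$ and $T\subseteq\cZ$ has density $t$, then
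\[
\E_{x,z}[a(x,z)S(x)T(z)]\le(1+\gamma)s^{1-1/k}t^{1-2/p}.
\]
\item[(M)] If $S\subseteq\cX$ and $T\subseteq\cZ$ have density at least $2^{-L}$, then $\|\E_{x\in S}\nu(x,\cdot)\|_q\le2$ and $\|\E_{z\in T}\nu(\cdot,z)\|_q\le2$.
\end{enumerate}
Then all but an $O(\sqrt\gamma)$ fraction of the rows $x'$ have mean at least $1-\sqrt\gamma$ and satisfy
\[
\Big(\E_x\langle a_x,a_{x'}\rangle^{100h}\Big)^{1/100h}\le1+O(\gamma).
\]
\end{lemma}

\begin{proof}
Put $n=100h$ and $H(x,x')=\langle a_x,a_{x'}\rangle$. Fix a set $S_0\subseteq\cX$ with density in $[2^{-L},2^{1-L}]$. Applying (S) to $S\cup S_0$, and using $u^{1-1/k}\le u+1/k$, we see that every set of rows of density $s$ has $\E[aS]\le s+2\gamma$. Hence the rows of mean above $2$ have density at most $2\gamma$. The rows of mean below $1-\sqrt\gamma$ have density at most $3\sqrt\gamma$. Discard both kinds as choices of $x'$.

In the same way, apply (M) to the level sets of $f$ enlarged by $S_0$. This gives
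\begin{equation}\label{eq:M}
\E_{x,z}[\nu(x,z)f(x)g(z)]\le2(\|f\|_1+1)\|g\|_{q^\star}\qquad\text{for }0\le f\le2^{L-1},\ g\ge0 .
\end{equation}

\emph{A tail bound.} Let $C_1\ge2$ be a large absolute constant, and let $C_1\gamma\le\log\Lambda\le p/4$. Put $\sigma=\Lambda^{-2n}$ and $S_{x'}=\{x:H(x,x')\ge\Lambda\}$. We claim that the set $\mathcal B$ of rows $x'$ for which $S_{x'}$ has density at least $\sigma$ has density $b<2^{-d}$.

Suppose not. Let $m=\lfloor p/(4\max(1,\log\Lambda))\rfloor\ge1$, so that $\sigma^{-m}\le2^{np/2}\le2^{L/2}$. For $x'\in\mathcal B$, let $\psi(\cdot,x')$ be $S_{x'}$ divided by its density. For other $x'$, let it be zero. Define
\[
\varphi(x',z)=\E_x\psi(x,x')a(x,z),\qquad K=(1+\gamma)\sigma^{-1/k}.
\]
Apply (S) to $S_{x'}$ and $T=\{z:\varphi(x',z)\ge Ku\}$. It shows that $T$ has density at most $u^{-p/2}$. Since $m\le p/4$, we get $\E_z\varphi(x',z)^m\le2K^m$. The same argument with $S=\cX$ gives $\E_z(\E_xa(x,z))^m\le2K^m$.

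The point is that $\varphi^m$ has essentially the same mean under $\nu$. Indeed, $\varphi(x',z)^m$ is the average over $x_1,\dots,x_m$ of $f(x')g(z)$, where
\[
f(x')=\prod_{i}\psi(x_i,x')\le\sigma^{-m},\qquad g(z)=\prod_ia(x_i,z)\in\{0,\Delta^m\}.
\]
We have $\|g\|_{q^\star}=\Delta^{m/q}\|g\|_1^{1-1/q}\le2^{\eps m}(\|g\|_1+1)$. On average over the $x_i$, the quantities $\|f\|_1\|g\|_1$, $\|g\|_1$ and $\|f\|_1$ are at most $2K^m$, $2K^m$ and $1$ respectively. So \eqref{eq:M} gives $\E[\nu\varphi^m]\le12(2^\eps K)^m$.

On the other hand, $\E_za(x',z)\varphi(x',z)\ge\Lambda$ for $x'\in\mathcal B$. By H\"older's inequality and (S),
\[
\Lambda b\le\E[a\varphi]\le\E[a\mathcal B]^{1-1/m}\,\E[a\varphi^m]^{1/m}\le(1+\gamma)\,b^{1-1/k-1/m}\,(12\cdot2^d)^{1/m}\,2^\eps K .
\]
As $b\ge2^{-d}$, this gives
\[
\log\Lambda\le O(\gamma)+\frac{3d}{m}+\frac{2n}{k}\log\Lambda\le O(\gamma)+O(\eps)\log\Lambda .
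\]
This is false when $C_1$ is large and $\eps$ is small, which proves the claim.

\emph{Summing the tails.} Use the claim for $\Lambda_i=2^{i\gamma}$, for all integers $i$ with $C_1\le i\le i_1=\lfloor p/(4\gamma)\rfloor$. This discards a further fraction of at most $i_12^{-d}\le\gamma$ of the rows. For a remaining row $x'$,
\[
\E_x\big[H^n\,\mathbf 1\{H<\Lambda_{i_1}\}\big]\le\Lambda_{C_1}^n+\sum_{i\ge C_1}\Lambda_{i+1}^n\Lambda_i^{-2n}\le2^{C_1\gamma n}+1 .
\]
The support of $a_{x'}$ has density at least $2^{-L}$, so (M) gives $\|H(\cdot,x')\|_q\le2^{d+2}\le\Lambda_{i_1}^{1/2}$. Since $q\ge2n$, the values $H\ge\Lambda_{i_1}$ contribute at most $\Lambda_{i_1}^{n-q}\Lambda_{i_1}^{q/2}\le1$ to the $n$-th moment. The lemma follows.
\end{proof}

\subsection{Products Are Near-Uniform}

\begin{lemma}\label{lem:positivity}
Let $f:U\times W\to\mathbb R_{\ge0}$ and $g:V\times W\to\mathbb R_{\ge0}$ have all row means equal to $1$, and let $n\ge1$ be an integer. Suppose that $\langle f_u,f_{u'}\rangle$ and $\langle g_v,g_{v'}\rangle$ both have $L^{nh}$ norm at most $1+\tau$. Then $\langle f_u,g_v\rangle-1$ has $L^h$ norm at most $(1+\tau)^n/n$.
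\end{lemma}

\begin{proof}
Let $\tilde f=f-1$, so that $\langle f_u,f_{u'}\rangle=1+\langle\tilde f_u,\tilde f_{u'}\rangle$. The moments
\[
m_i(f)=\E_{u,u'}\langle\tilde f_u,\tilde f_{u'}\rangle^i=\E_{w_1,\dots,w_i}\Big(\E_u\prod_l\tilde f(u,w_l)\Big)^2
\]
are non-negative. The binomial theorem therefore gives $n^hm_h(f)\le\binom{nh}{h}m_h(f)\le(1+\tau)^{nh}$, and likewise for $g$. Finally, $h$ is even and $\langle f_u,g_v\rangle-1=\langle\tilde f_u,\tilde g_v\rangle$. By Cauchy--Schwarz over $w_1,\dots,w_h$, the $h$-th moment of this quantity is at most $(m_h(f)m_h(g))^{1/2}$.
\end{proof}

\section{Flat Sets}

\begin{definition}
A set $X\subseteq G$ is \emph{$\delta$-flat below $B$} if $\|X*\mu_{\tilde B}\|_\infty\le\delta$ for every descendant $\tilde B$ of $B$ that lies one, two or three generations below $B$.
\end{definition}

\begin{lemma}\label{lem:flat}
Let $B$ have depth $O_\eps(L)$, let $B'$ be a child of $B$, and let $B''$ be a child of $B'$. Let $B^{1},B^{2}\in\{B,B',B''\}$. Suppose that $X$ is $\delta$-flat below $B$, with $\delta\ge2^{-L}$. Suppose that $S$ lies in a translate of $B^1$, and $|S|\ge2^{-4L}|B^1|$. Then
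\[
f(z)=\E_{s\in S}X(z+s)
\]
has $L^q$ norm at most $(1+\eps)\delta$ on every translate of $B^2$.
\end{lemma}

Bohr sets are symmetric, so the lemma also holds with $X(-z-s)$ or $X(s-z)$ in place of $X(z+s)$.

\begin{proof}
After translating $X$, we may assume that $S\subseteq B^1$ and that the conclusion fails on $B^2$ itself. Let $V$ be a regular dilate of $B''$ by a factor in $[\eta/2,\eta]$. Let $V'$ be a regular dilate of $V$ by such a factor. Put $E=\{f\ge(1+\eps/2)\delta\}$.

\emph{Sifting.} Take $u\in B^2+V$ and $v\in V$ uniformly. The law of $u+v$ is at least $\mu_{B^2}/2$ pointwise, so $\E f(u+v)^q\ge\frac12((1+\eps)\delta)^q$. As $q$ is large, at most an $\eps/40$ fraction of this expectation comes from $u+v\notin E$. Now
\[
f(u+v)=\frac{|B^1+V|}{|S|}\E_{w\in B^1+V}X(u+w)S(w-v).
\]
Choose $w_1,\dots,w_q\in B^1+V$ at random. Let $U_0$ be the set of $u$ with $u+w_l\in X$ for all $l$, and let $V_0$ be the set of $v$ with $w_l-v\in S$ for all $l$. Let $\theta$ be the product of their densities in $B^2+V$ and $V$. Let $\xi$ be the fraction of pairs in $U_0\times V_0$ whose sum is not in $E$. Expanding $f^q$ gives
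\[
\E[\theta(1-20\xi/\eps)]\ge\frac12\Big(\frac{|S|}{|B^1+V|}\Big)^q\E f(u+v)^q\ge2^{-O(Lq)}.
\]
Fix a choice with $\theta\ge2^{-O(Lq)}$ and $\xi\le\eps/20$.

\emph{Almost-periods.} This is the argument of Croot and Sisask \cite{CS}. Let $\ell=10L+1$, $D=B^2+V+V$ and $g(u)=\E_{v\in V_0}E(u+v)$. Let $r=O(Lq)$ be an even integer with $|D|/|U_0|\le2^r$.

For $\mathbf v\in G^m$, put $g_{\mathbf v}(u)=\frac1m\sum_iE(u+v_i)$. Call $\mathbf v$ \emph{good} if $\|g-g_{\mathbf v}\|_{L^r(D)}\le\eps/(80\ell)$. By Hoeffding's inequality, for uniform $\mathbf v\in V_0^m$ we have $\E|g(u)-g_{\mathbf v}(u)|^r\le O(r/m)^{r/2}$ for each $u$. So for some $m=O(r\ell^2/\eps^2)$, at least half of $V_0^m$ is good.

For $\mathbf v\in V_0^m$ and $t\in V'$, the tuple $\mathbf v+(t,\dots,t)$ lies in $(V+V')^m$. By the pigeonhole principle, there is a tuple $\mathbf y$ such that
\[
P=\{t\in V':\mathbf y-(t,\dots,t)\text{ is good}\}
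\]
has density at least $\frac12(|V_0|/|V+V'|)^m\ge2^{-O_\eps(L^6)}$ in $V'$.

Let $t\in P$, and let $U'$ be a translate of $U_0$ with $U'+t\subseteq D$. Then H\"older's inequality gives
\[
\E_{u\in U'}|g(u+t)-g_{\mathbf y}(u)|\le\eps/(40\ell).
\]
Fix $t_0\in P$ and put $P'=P-t_0$. All the translates that occur when we add up to $\ell$ elements of $P'$ stay inside $D$. So each addition changes the mean of $g$ on the current translate of $U_0$ by at most $\eps/(20\ell)$. Hence the distribution $\mu_{U_0}*\mu_{V_0}*\mu_{P'}^{*\ell}$ gives $E$ mass at least $1-\eps/10$. The mean of $f$ under it is thus at least $(1+\eps/4)\delta$. It follows that for some $z_0$,
\begin{equation}\label{eq:gain}
\sum_xX(z_0+x)\,(\mu_S*\mu_{P'}^{*\ell})(x)\ge(1+\eps/4)\delta .
\end{equation}

\emph{Bootstrapping.} Apply Lemma~\ref{lem:chang} to $P\subseteq V'$ with $\nu=\eta$, and shrink the resulting Bohr set to a regular subset $\tilde B$ of $V'$. We have added $O_\eps(L^6)$ characters, and the radius can be kept above $\eta^4$ times that of $B''$. So $\tilde B$ is a child of $B''$, provided that $C_\eps$ is large enough.

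Every Fourier coefficient of $\mu_{P'}^{*\ell}-\mu_{P'}^{*\ell}*\mu_{\tilde B}$ has modulus at most $\max(\eta,2^{1-\ell})=\eta$. By Parseval, its convolution with $\mu_S$ has unnormalized $\ell^2$ norm at most $\eta|S|^{-1/2}$. That convolution is supported on at most $2|B^1|$ points. So inserting $\mu_{\tilde B}$ into \eqref{eq:gain} changes the left side by at most $\eta(2|B^1|/|S|)^{1/2}<\eps\delta/4$. This gives $\|X*\mu_{\tilde B}\|_\infty>\delta$, a contradiction.
\end{proof}

\section{Proof of the Corners Bound}

Let $A\subseteq G\times G$ have density at least $2^{-d}$. Assume that every Bohr set of the depths $O_\eps(L)$ used below has at least $2^{10L}$ elements. We show that $A$ contains a corner. By \eqref{eq:size} and the remark after it, the assumption holds if $\log|G|\ge Cd^{27}$. It also holds if $G$ has exponent $m$ and $\log|G|\ge Cd^{21}\log m$. So this proves Theorem~\ref{thm:corners}.

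\subsection{The Potential}\label{sec:potential}

Given sets $X,Y,Z\subseteq G$, define
\[
\Pi(x,y)=X(x)Y(y),\qquad \Sigma(x,y)=\Pi(x,y)Z(-x-y),\qquad F(x,y)=\Sigma(x,y)A(x,y).
\]
Let $B$ be a Bohr set of depth $j$, and let $w\in G^2$ be a \emph{center}. Let $\alpha\le\sigma\le\pi\le1$ be the averages of $F,\Sigma,\Pi$ on $w+B\times B$. Put $\lambda_1=10^{-6}\eps^2$ and $\kappa=\lambda_1/(2k)$. Define
\[
\Phi=\max\ e^{-\kappa j}\cdot\frac{\alpha}{\sigma}\cdot\Big(\frac{\sigma}{\pi}\Big)^{1/p}\cdot\pi^{1/k},
\]
where the maximum is over all $X,Y,Z,B,w$ with $\sigma>0$. It is attained, since each depth gives finitely many values and $e^{-\kappa j}\to0$. Taking every set equal to $G$ shows that $\Phi\ge2^{-d}$. By definition,
\begin{equation}\label{eq:key}
\alpha\le\Phi\,e^{\kappa j}\,\sigma^{1-1/p}\,\pi^{1/p-1/k}.
\end{equation}
The two exponents are positive and sum to less than $1$. So \eqref{eq:key} remains true when $\alpha,\sigma,\pi$ are replaced by their averages over any set of centers.

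\subsection{Flattening}

We first cut a single set into flat pieces.

\begin{lemma}\label{lem:greedy}
Let $X^\circ$ lie in a translate of $B^\circ$, with density $\delta^\circ$ there. Let $B$ be $B^\circ$ or a descendant of it, of depth $O_\eps(L)$, and let $0<\lambda\le1/10$. There are disjoint sets $X_1,X_2,\ldots\subseteq X^\circ$ that cover all but $\eta|B^\circ|$ points of $X^\circ$ and have the following properties.

Each $X_i$ lies in a translate of a descendant $B_i$ of $B$, with density $\delta_i$ there. Here $B_i$ is $j_i$ generations below $B$, with $1\le j_i\le O(L/\lambda)$. Moreover:
\begin{enumerate}
\item $\|X_i*\mu_{\tilde B}\|_\infty\le e^{\lambda j}\delta_i$ for every descendant $\tilde B$ that is $j$ generations below $B_i$;
\item $\delta_i\ge\frac14e^{\lambda j_i}r_i\delta^\circ$, where $r_i$ is the fraction of $X^\circ$ outside $X_1\cup\dots\cup X_{i-1}$.
\end{enumerate}
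\end{lemma}

\begin{proof}
While $r_i\delta^\circ>\eta$, consider all translates of all descendants of $B$. For one that is $j\ge1$ generations below $B$, multiply the density of the remaining points in it by $e^{-\lambda j}$. Choose a translate maximizing this product, and let $X_i$ consist of the remaining points in it. Maximality gives (1). By averaging, some translate of a child of $B$ has density at least $r_i\delta^\circ/2$. This gives (2), and (2) bounds $j_i$.
\end{proof}

Since the $r_i$ decrease by $|X_i|/|X^\circ|$ at each step, we have
\begin{equation}\label{eq:integral}
\sum_i\frac{|X_i|}{|X^\circ|}\,r_i^{-1/2}\le\int_0^1r^{-1/2}\,dr=2 .
\end{equation}

\begin{prop}\label{prop:flatten}
There are sets $X,Y,Z$, points $y_0,z_0$, numbers $\delta_X,\delta_Y\le1$ with $\delta_X\delta_Y\ge2^{-L/2}$, and Bohr sets $B,B',B'',B'''$ with the following properties. Each Bohr set is a child of the previous one, and $B'''$ has depth $j=O_\eps(L)$. Put
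\[
J_0=y_0+B,\qquad K=z_0+B',\qquad I_0=-z_0-J_0 .
\]
Let $\bar\alpha$ and $\bar\sigma$ be the averages of $F(-y-z,y)$ and $\Sigma(-y-z,y)$ over $y\in J_0$, $z\in K$. Then:
\begin{enumerate}
\item[(a)] $X$ is $(1+\eps)\delta_X$-flat below $B$, and $Y$ is $(1+\eps)\delta_Y$-flat below $B$;
\item[(b)] $X$ has density at least $(1-2\eps)\delta_X$ on $I_0$, and $Y$ has density $\delta_Y$ on $J_0$;
\item[(c)] $\bar\alpha\ge(1-O(\eps))\,\Phi e^{\kappa j}\,\bar\sigma^{1-1/p}(\delta_X\delta_Y)^{1/p-1/k}$ and $\bar\alpha\ge2^{-h/2}\delta_X\delta_Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a maximizer $X^\circ,Y^\circ,Z,B^\circ,w^\circ$, with depth $j^\circ$ and averages $\alpha^\circ,\sigma^\circ,\pi^\circ$. We may assume that $X^\circ\times Y^\circ\subseteq w^\circ+B^\circ\times B^\circ$. Each of the four factors in the potential lies between $2^{-d}$ and $1$. Hence $j^\circ=O_\eps(L)$ and $\alpha^\circ\ge2^{-d-dp-dk}\ge2^{-L/2}$.

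\emph{The cells.} Apply Lemma~\ref{lem:greedy} to $X^\circ$, with $B=B^\circ$ and $\lambda=\lambda_1$. For each piece $X_i$, apply it again to $Y^\circ$, with $B=B_i$ and $\lambda=\lambda_2:=\eps/4$. This partitions $X^\circ\times Y^\circ$, apart from $2\eta|B^\circ|^2$ points, into rectangles $X\times Y$.

Fix one rectangle, with $X=X_i$. Write $\delta_X,j_1,r$ for the parameters $\delta_i,j_i,r_i$ of $X$, and $\delta_Y,j_2,r'$ for those of $Y$. Let $J_0=y_0+B$ be the translate in which $Y$ was found. Fix successive children $B',B'',B'''$ below $B$, and put $J^+=J_0+B'''$.

A \emph{cell} $\omega$ consists of a rectangle and a point $z_0\in G$. Its centers are the pairs $(x,y)$ with $y\in J^+$ and $-x-y\in z_0+B'$. Let $\alpha_\omega,\sigma_\omega,\pi_\omega$ be the averages over these centers of $\alpha,\sigma,\pi$, computed for $X,Y,Z$ and $B'''$. Let $\xi_\omega$ be the average of $(X*\mu_{B'''})(x)$ over the same centers.

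As $z_0$ varies, every center at which $\pi>0$ is used equally often. So, for a fixed rectangle,
\begin{equation}\label{eq:sums}
|J^+|\sum_{z_0}\alpha_\omega=\sum_{G^2}F,\quad
|J^+|\sum_{z_0}\sigma_\omega=\sum_{G^2}\Sigma,\quad
|J^+|\sum_{z_0}\pi_\omega=|X||Y|,\quad
\sum_{z_0}\xi_\omega=|X| .
\end{equation}
Since $B$ is a proper descendant of $B_i$, at most $(1+o(1))|B_i|$ points $z_0$ have $\xi_\omega>0$. We ignore the cells with $\pi_\omega=0$. Give each other cell the weight
\[
\theta_\omega=\frac{|J^+|\,\pi_\omega}{|X^\circ||Y^\circ|},\qquad\text{so that}\qquad\sum_\omega\theta_\omega\le1 .
\]

\emph{Cells are rarely much sparser than expected.} Put $U_\omega=\pi_\omega/(\pi^\circ e^{\lambda_1j_1+\lambda_2j_2})$. For a fixed rectangle, Cauchy--Schwarz and \eqref{eq:sums} give
\[
|J^+|\sum_{z_0}\pi_\omega^{1/2}\le\big(2|B_i||J^+||X||Y|\big)^{1/2}\le2|X||Y|(\delta_X\delta_Y)^{-1/2}.
\]
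Also $\delta_X\delta_Y\ge\frac1{16}rr'\pi^\circ e^{\lambda_1j_1+\lambda_2j_2}$ by Lemma~\ref{lem:greedy}(2). Using \eqref{eq:integral} twice, we obtain
\begin{equation}\label{eq:U}
\sum_\omega\theta_\omega U_\omega^{-1/2}\le8\sum_{X\times Y}\frac{|X||Y|}{|X^\circ||Y^\circ|}(rr')^{-1/2}\le32 .
\end{equation}

\emph{Many cells are nearly optimal.} The depth of $B'''$ is $j=j^\circ+j_1+j_2+3$. By \eqref{eq:key}, there is $t_\omega\in[0,1]$ with
\begin{equation}\label{eq:t}
\alpha_\omega=t_\omega\,\Phi e^{\kappa j}\,\sigma_\omega^{1-1/p}\,\pi_\omega^{1/p-1/k}.
\end{equation}
We take $t_\omega=0$ if $\sigma_\omega=0$. Put
\[
c_\omega=\frac{|J^+|\sigma_\omega}{|B^\circ|^2\sigma^\circ},\qquad
\rho_\omega=t_\omega^k\,e^{k\kappa(j-j^\circ)}\,\frac{\pi^\circ}{\pi_\omega}.
\]
Then $\sum c_\omega\le1$. Recall that \eqref{eq:key} is an equality at the maximizer. Summing \eqref{eq:t} by means of \eqref{eq:sums}, and applying H\"older's inequality twice, gives
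\[
1-2^{-8L}\le\sum_\omega c_\omega^{1-1/p}\theta_\omega^{1/p}\rho_\omega^{1/k}\le\Big(\sum_\omega\theta_\omega\rho_\omega^{p/k}\Big)^{1/p}\le\Big(\sum_\omega\theta_\omega\rho_\omega^{1/4}\Big)^{4/k}.
\]
Thus $\sum\theta_\omega\rho_\omega^{1/4}\ge1/2$.

Let $v_\omega=(t_\omega^ke^{-\lambda_2j_2/2})^{1/2}\in[0,1]$. Since $k\kappa=\lambda_1/2$ and $\lambda_1\le\lambda_2$, we have $\rho_\omega\le2v_\omega^2/U_\omega$. Cauchy--Schwarz and \eqref{eq:U} now give $\sum\theta_\omega v_\omega\ge1/200$. So the cells with $v_\omega\ge1/400$ have total weight at least $1/400$. Each of them satisfies
\begin{equation}\label{eq:good}
t_\omega^k\ge400^{-2}\qquad\text{and}\qquad j_2\le100/\eps .
\end{equation}

\emph{The set $X$ survives.} Fix a rectangle with $j_2\le100/\eps$, and put $\eps_1=\eps/4000$. Then $e^{\lambda_1(j_2+3)}\le1+\eps_1$ and $e^{3\lambda_2}\le1+\eps$. So Lemma~\ref{lem:greedy}(1) gives (a), and in fact $X$ is $(1+\eps_1)\delta_X$-flat below $B$.

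In particular $\xi_\omega\le(1+\eps_1)\delta_X$, while $\sum_{z_0}\xi_\omega=\delta_X|B_i|$. Therefore at most $(2\eps_1/\eps)|B_i|$ points $z_0$ have $0<\xi_\omega<(1-\eps)\delta_X$. The corresponding cells have $\pi_\omega\le(1+\eps)\delta_X\delta_Y$. Their total weight, over all such rectangles, is at most $4\eps_1/\eps=1/1000$. Hence some cell satisfies both \eqref{eq:good} and $\xi_\omega\ge(1-\eps)\delta_X$. Fix it.

\emph{Conclusion.} By regularity, $\alpha_\omega,\sigma_\omega,\xi_\omega$ differ negligibly from $\bar\alpha$, $\bar\sigma$ and the density of $X$ on $I_0$. Next, $\pi_\omega$ is the average of the product of $X*\mu_{B'''}$ and $Y*\mu_{B'''}$. Each factor has mean within a factor $1-O(\eps)$ of its upper bound from (a). So $\pi_\omega=(1\pm O(\eps))\delta_X\delta_Y$.

Finally, \eqref{eq:t} and $\Phi\ge2^{-d}$ show that each of $\alpha_\omega/\sigma_\omega$, $(\sigma_\omega/\pi_\omega)^{1/p}$ and $\pi_\omega^{1/k}$ is at least $t_\omega2^{-d}$. With \eqref{eq:good}, this yields $\pi_\omega=\Omega(2^{-dk})$ and $\alpha_\omega/\pi_\omega=\Omega(2^{-d-dp})$. These bounds give $\delta_X\delta_Y\ge2^{-L/2}$ and the second part of (c). They also show that the negligible errors are harmless. So (b) holds, and \eqref{eq:t} gives the first part of (c).
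\end{proof}

\subsection{Finding a Corner}

Fix the objects of Proposition~\ref{prop:flatten}. Replace $Z$ by $Z\cap K$, which changes neither $\bar\alpha$ nor $\bar\sigma$. Put
\[
\zeta=|Z|/|K|,\qquad \beta=\Phi e^{\kappa j}(\delta_X\delta_Y)^{-1/k}\zeta^{-1/p},\qquad M=\beta\,\delta_X\delta_Y\,\zeta .
\]
Note that $\zeta\ge\bar\alpha\ge2^{-L}$, so $\zeta^{-1/q}\le2^\eps$. Also $\beta\ge2^{-d}$. We show that $M$ is essentially the value of $\bar\alpha$, and that no rectangle beats it by much.

\begin{lemma}\label{lem:mass}
$\bar\alpha\ge(1-O(\eps))M$.
\end{lemma}

\begin{proof}
Let $D(z)=\E_{y\in J_0}Y(y)X(-y-z)$, so that $\bar\sigma=\E_{z\in K}Z(z)D(z)$. For $u\in K$, $v\in B''$ and $y\in J_0$, put $f(u,y)=X(-y-u)$ and $g(v,y)=Y(y-v)$. By regularity, $D(u+v)$ differs negligibly from $\langle f_u,g_v\rangle$.

By (b), all rows of $f$ have mean at least $(1-3\eps)\delta_X$, and all rows of $g$ have mean at least $(1-\eps)\delta_Y$. Divide each row by its mean. Lemma~\ref{lem:flat}, with $S$ the support of one row, shows that both Gram matrices now have $L^q$ norm $1+O(\eps)$. Apply Lemma~\ref{lem:positivity} with $n=1/\eps$, followed by Markov's inequality. We get $D(u+v)\ge(1-O(\eps))\delta_X\delta_Y$, except with probability $2^{-h}$.

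The law of $u+v$ is negligibly close to $\mu_K$. Therefore $\bar\sigma\ge(1-O(\eps))\delta_X\delta_Y(\zeta-2^{1-h})$. Since $\bar\sigma\ge2^{-h/2}\delta_X\delta_Y$, this implies $\bar\sigma\ge(1-O(\eps))\delta_X\delta_Y\zeta$. Substitute this into (c).
\end{proof}

For a translate $I$ of $B''$ and sets $S\subseteq X\cap I$ and $T\subseteq Z$, put
\[
A_I(S,T)=\E_{x\in I,\,z\in K}S(x)T(z)F(x,-x-z).
\]

\begin{lemma}\label{lem:spread}
If $|S|\ge2^{-4L}|I|$, then
\[
A_I(S,T)\le(1+O(\eps))\,M\Big(\frac{|S|}{\delta_X|I|}\Big)^{1-1/k}\Big(\frac{|T|}{|Z|}\Big)^{1-2/p}.
\]
\end{lemma}

\begin{proof}
Put $s=|S|/|I|$ and $t=|T|/|K|$. Use \eqref{eq:key} for the sets $S,Y,T$ and the Bohr set $B'''$. Average it over the centers $(x,y)$ with $x\in I+B'''$ and $-x-y\in K+B'''+B'''$. These include every center with $\sigma>0$, and there are $(1+o(1))|I||K|$ of them. So the average of $\alpha$ is $(1-o(1))A_I(S,T)$.

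By flatness of $Y$, the average of $\pi$ is at most $(1+\eps)\delta_Ys$. By H\"older's inequality and Lemma~\ref{lem:flat}, the average of $\sigma$ is at most
\[
s\E_{z\in K}\Big[T(z)\E_{x\in S}Y(-x-z)\Big]\le(1+\eps)^2\delta_Y\,s\,t^{1-1/q}.
\]
Hence $A_I(S,T)\le(1+O(\eps))\Phi e^{\kappa j}(\delta_Ys)^{1-1/k}t^{1-1/p-1/q}$. Now use the definition of $M$, the bound $\zeta^{-1/q}\le2^\eps$, and $q\ge p$.
\end{proof}

\paragraph{Good rows.}
Write $|X\cap I|=\xi\delta_X|I|$. Flatness gives $\xi\le1+\eps$. So $A_I(X\cap I,Z)\le(1+O(\eps))M$ for every $I$; when $X\cap I$ is too small for Lemma~\ref{lem:spread}, this is trivial. Call $I$ \emph{full} if $A_I(X\cap I,Z)\ge(1-\sqrt\eps)M$. In that case Lemma~\ref{lem:spread} gives $\xi\ge1-O(\sqrt\eps)$.

For full $I$, define matrices on $(X\cap I)\times Z$ by
\[
a(x,z)=\frac{F(x,-x-z)}{\beta\delta_Y},\qquad \nu(x,z)=\frac{Y(-x-z)}{\delta_Y}.
\]
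We check the hypotheses of Lemma~\ref{lem:sifting}.
\begin{itemize}
\item Both sides have at least $2^L$ elements, by our assumption on Bohr sets.
\item Since $\beta\ge2^{-d}$, we have $a\le2^d\nu$ and $\Delta=1/(\beta\delta_Y)\le2^{L-1}$.
\item We have $\E[a(x,z)S(x)T(z)]=A_I(S,T)/(\xi M)$. So $\E a\ge1-2\sqrt\eps$, and (S) follows from Lemma~\ref{lem:spread}.
\item The sets $X\cap I$ and $Z$ have density at least $2^{-L}$ in $I$ and $K$. Restricting to them increases $L^q$ norms by a factor of at most $2^\eps$. So (M) follows from Lemma~\ref{lem:flat}.
\end{itemize}
Let $X_I$ be the set of rows that satisfy the conclusion of Lemma~\ref{lem:sifting}. Then
\begin{equation}\label{eq:rows}
A_I(X_I,Z)\ge(1-O(\eps^{1/4}))M .
\end{equation}
If $I$ is not full, put $X_I=\emptyset$.

The potential is symmetric in $X$ and $Y$. So for every translate $J$ of $B''$, the same argument gives a set $Y_J\subseteq Y\cap J$ of good rows of the matrix $b(y,z)=F(-y-z,y)/(\beta\delta_X)$.

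\paragraph{Choosing the windows.}
Take $y_1\in J_0$, $z_1\in K$ and $s,s'\in B''$ uniformly and independently. Put
\[
x_1=-y_1-z_1,\quad I=x_1+B'',\quad J=y_1+B'',\quad x=x_1+s,\quad y=y_1+s',\quad z=-x-y .
\]
Up to negligible errors in total variation, the following hold:
\begin{itemize}
\item $(y,z)$ is uniform on $J_0\times K$;
\item $(x_1,s,z)$ is uniform on $I_0\times B''\times K$;
\item $(y_1,s',z)$ is uniform on $J_0\times B''\times K$.
\end{itemize}
So $\E F(x,y)$ and $\E A_I(X\cap I,Z)$ both differ negligibly from $\bar\alpha$. By Lemma~\ref{lem:mass} and the upper bound on $A_I$, we have $\bar\alpha=(1\pm O(\eps))M$. By Markov's inequality, $I$ is full with probability $1-O(\sqrt\eps)$.

Now \eqref{eq:rows} gives $\E[F(x,y)X_I(x)]\ge(1-O(\eps^{1/4}))\bar\alpha$. The same holds with $Y_J(y)$ in place of $X_I(x)$. Consequently $\E[F(x,y)X_I(x)Y_J(y)]\ge\bar\alpha/2$. Fix $I$ and $J$ for which the conditional expectation is at least $\bar\alpha/2$. By (a), $|X_I||Y_J|\le2\delta_X\delta_Y|B''|^2$. So by (c),
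\begin{equation}\label{eq:dense}
\text{$A$ has density at least $2^{-h/2-2}$ in $X_I\times Y_J$.}
\end{equation}

\paragraph{The corner.}
Restrict $a$ and $b$ to the rows in $X_I$ and $Y_J$, and divide each row by its mean. By Lemma~\ref{lem:sifting}, both Gram matrices then have $L^{100h}$ norm at most $1+O(\eps^{1/4})\le1.01$. By Lemma~\ref{lem:positivity}, the inner products between the two sets of rows are within $1.01^{100}/100<1/32$ of $1$ in $L^h$. So at most a $16^{-h}$ fraction of them are below $1/2$.

Comparing with \eqref{eq:dense}, we find $(x,y)\in A$ with $\langle a_x,b_y\rangle\ge1/4$ for the original rows. The number of $z$ with $(x,-x-z)\in A$ and $(-y-z,y)\in A$ is then at least
\[
\tfrac14\beta^2\delta_X\delta_Y|Z|\ge2^{-2L}|K|\ge2 .
\]
One of them has $e=-x-y-z\ne0$. Thus $A$ contains the corner $(x,y),(x+e,y),(x,y+e)$, and Theorem~\ref{thm:corners} is proved. \qed

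\section{Number-on-Forehead Communication Lower Bound}

The reduction is the standard one from \cite{CFL}.

\begin{proof}[Proof of Theorem~\ref{thm:nof}]
A non-deterministic protocol of cost $C$ covers the solutions of $x+y+z=N$ by $2^C$ cylinder intersections, each of which contains only solutions. One of them contains $\Omega(2^{-C}N^2)$ solutions. Let $A\subseteq[N]^2$ be its projection to $(x,y)$.

Suppose that $A$ contains $(x,y)$, $(x+e,y)$ and $(x,y+e)$, and put $z=N-x-y-e$. The triple $(x,y,z)$ shares each of its three pairs of coordinates with one of the corresponding solutions. So it lies in the cylinder intersection, which forces $e=0$. Hence $A$ is corner-free, and Theorem~\ref{thm:corners} gives $C=\Omega((\log N)^{1/27})$.

The same argument in $G=\F_2^n$, which has exponent $2$, gives $C=\Omega(n^{1/21})$.
\end{proof}

\begin{thebibliography}{JLL+25}

\bibitem[AS74]{AS} M. Ajtai and E. Szemer\'edi. Sets of lattice points that form no squares. \emph{Studia Sci. Math. Hungar.}, 9:9--11, 1974.

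\bibitem[Beh46]{Beh} F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem[BS23]{BS2} T. F. Bloom and O. Sisask. An improvement to the Kelley--Meka bounds on three-term arithmetic progressions. arXiv:2309.02353, 2023.

\bibitem[CFL83]{CFL} A. K. Chandra, M. L. Furst, and R. J. Lipton. Multi-party protocols. In \emph{STOC}, 1983.

\bibitem[CFZ15]{CFZ} D. Conlon, J. Fox, and Y. Zhao. A relative Szemer\'edi theorem. \emph{Geom. Funct. Anal.}, 25:733--762, 2015.

\bibitem[CS10]{CS} E. Croot and O. Sisask. A probabilistic technique for finding almost-periods of convolutions. \emph{Geom. Funct. Anal.}, 20:1367--1396, 2010.

\bibitem[JLL+25]{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni, and M. Sawhney. Quasipolynomial bounds for the corners theorem. In \emph{FOCS}, 2025. arXiv:2504.07006.

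\bibitem[KL25]{KL} Z. Kelley and X. Lyu. More efficient sifting for grid norms, and applications to multiparty communication complexity. arXiv preprint, 2025.

\bibitem[KLM24]{KLM} Z. Kelley, S. Lovett, and R. Meka. Explicit separations between randomized and deterministic Number-on-Forehead communication. In \emph{STOC}, 2024.

\bibitem[KM23]{KM} Z. Kelley and R. Meka. Strong bounds for 3-progressions. In \emph{FOCS}, 2023.

\bibitem[Rag26]{Rag} R. Raghavan. Improved bounds for 3-progressions. arXiv:2603.27045, 2026.

\bibitem[Shk06]{Shk} I. D. Shkredov. On a generalization of Szemer\'edi's theorem. \emph{Proc. London Math. Soc.}, 93:723--760, 2006.

\bibitem[SS16]{SS} T. Schoen and O. Sisask. Roth's theorem for four variables and additive structures in sums of sparse sets. \emph{Forum Math. Sigma}, 4:e5, 2016.

\bibitem[TV06]{TV} T. Tao and V. Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.

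\end{thebibliography}

\end{document}
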